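\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\RSS}{\operatorname{RSS}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\argmin}{\operatorname*{argmin}}
\newcommand{\bh}{\widehat\beta}
\newcommand{\bsub}{\widehat\beta_{\mathrm{sub}}}
\newcommand{\oP}{o_{\P}}
\newcommand{\OP}{O_{\P}}

\title{SLOPE is Minimax Among Symmetric Convex Programs,\\ and Minimax Outright Exactly When $k\log(p/k)=o(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

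\begin{abstract}
We study the estimation of a $k$-sparse vector from $y=X\beta+z$, where $X$ is $n\times p$ with i.i.d.\ $\N(0,1/n)$ entries, the noise is Gaussian with variance $\sigma^2$, and $k/p\to0$. Su and Cand\`es proved that SLOPE with inflated Benjamini--Hochberg weights is asymptotically minimax when $(k\log p)/n\to0$. Put $\delta=2k\log(p/k)/n$. We show that with no inflation the worst-case squared error of SLOPE is
\[
(1+o(1))\,n\sigma^2\,\frac{\delta}{1-\delta}
\]
in probability whenever $\limsup\delta<1$. The same holds for square-root SLOPE, which does not use $\sigma$. No estimator that minimizes a convex loss plus a symmetric convex penalty does better, and all of them have unbounded error once $\liminf\delta>1$. We also determine the minimax risk $R$ over all estimators. It equals $(1+o(1))\,n\sigma^2(e^\delta-1)$ for bounded $\delta$, and $\log(1+R/(n\sigma^2))\sim 2k\log(p/k)/(n-k)$ for all $k\le n-3$. A single subset selection rule attains it without knowing $k$ or $\sigma$. Hence SLOPE is asymptotically minimax if and only if $\delta\to0$.
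\end{abstract}

\section{Introduction}

A procedure built to control false discoveries can turn out to be an optimal estimator. Abramovich, Benjamini, Donoho and Johnstone \cite{ABDJ} showed this for a sparse mean vector in white noise: thresholding at the level chosen by the Benjamini--Hochberg (BH) procedure attains the minimax risk over a wide range of unknown sparsity levels. Su and Cand\`es \cite{SC} found the counterpart for regression. Their model, which is also ours, is
\begin{equation}\label{eq:model}
y=X\beta+z,\qquad X_{ij}\ \text{i.i.d.}\ \N(0,1/n),\qquad z\sim\N(0,\sigma^2I_n),
\end{equation}
where $X\in\R^{n\times p}$ is independent of $z$ and $\|\beta\|_0\le k$. Fix $0<q<1$. The BH weights and the sorted $\ell_1$ norm are
\[
\lambda_i=\Phi^{-1}\Big(1-\frac{iq}{2p}\Big),\qquad J(b)=\sum_{i=1}^p\lambda_i|b|_{(i)},
\]
where $|b|_{(1)}\ge\dots\ge|b|_{(p)}$. The SLOPE estimate \cite{slope} minimizes
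\begin{equation}\label{eq:slope}
\tfrac12\|y-Xb\|^2+\sigma J(b).
\end{equation}
The main theorem of \cite{SC} assumes $k/p\to0$ and $(k\log p)/n\to0$, and multiplies the weights by $1+\epsilon$ for a fixed $\epsilon\in(0,1)$. It bounds the squared error by $(1+3\epsilon)\,2\sigma^2k\log(p/k)$ with probability tending to one. A companion lower bound shows that the constant $2$ is best possible.

Much has been added since. Bellec, Lecu\'e and Tsybakov \cite{BLT} obtained the rate $k\log(p/k)$ for SLOPE under restricted eigenvalue conditions, with larger weights and constants. High-probability bounds with the constant $2$ are known for the Lasso tuned with $k$ \cite{Bellec,BK}, for sorted concave penalties \cite{FZ} and for iterative hard thresholding \cite{Ndaoud}. Guo, Ghosh, Weng and Maleki \cite{GGWM} proved that the minimax risk in expectation is $(1+o(1))\,2\sigma^2k\log(p/k)$, using an estimator that knows $k$ and $\sigma$. All these sharp constants concern the regime in which
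\begin{equation}\label{eq:delta}
\delta=\frac{2k\log(p/k)}{n}
\end{equation}
tends to zero. Outside it, Verzelen \cite{Verzelen} showed that the minimax risk grows exponentially in $\delta$, with unspecified constants in front and in the exponent. Exact formulas for SLOPE exist when $k$, $n$ and $p$ are proportional \cite{BKRS,WWM}, but that scaling excludes $k/p\to0$.

This paper removes both the inflation and the condition $\delta\to0$. Throughout, we consider a sequence of problems $(k,n,p)$ with $k\ge1$ and $k/p\to0$.

\subsection{SLOPE}

Our first result also covers square-root SLOPE \cite{SvdG,Derumigny}, which does not involve $\sigma$ and minimizes
\begin{equation}\label{eq:sqrt}
\sqrt n\,\|y-Xb\|+J(b).
\end{equation}

\begin{theorem}\label{thm:slope}
Fix $0<q<1$ and suppose that $k/p\to0$ and $\limsup\delta<1$. Let $\bh$ be any minimizer of \eqref{eq:slope} or of \eqref{eq:sqrt}. Then for every $\epsilon>0$,
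\begin{equation}\label{eq:main}
\sup_{\|\beta\|_0\le k}\P\left(\|\bh-\beta\|^2>(1+\epsilon)\,\frac{2\sigma^2k\log(p/k)}{1-\delta}\right)\longrightarrow0.
\end{equation}
Moreover, uniformly over $k$-sparse $\beta$, we have $\|\bh-\beta^\circ\|^2=\oP(\sigma^2k\log(p/k))$, where $\beta^\circ$ is the deterministic vector
\[
\beta^\circ=\argmin_b\ \sqrt n\sqrt{n\sigma^2+\|b-\beta\|^2}+J(b).
\]
\end{theorem}

Here $\epsilon$ appears only in the conclusion, so one estimator attains the exact constant. The gain in sample size can be large. For $k=p/\log p$, the theorem of \cite{SC} needs $n\gg p$, whereas Theorem~\ref{thm:slope} applies as soon as $n\ge(2+c)\,p\log\log p/\log p$ for some $c>0$.

The shape $\delta/(1-\delta)$ is familiar from the noise sensitivity of a suitably tuned Lasso \cite{DMM,OTH}. The point of the theorem is that the BH weights reach it with no tuning. This is not obvious, because estimation error acts as extra noise, against which these weights look too small. Section~\ref{sec:trial} shows that the excess can be absorbed by many tiny false coefficients of negligible Euclidean norm.

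The proof also bounds the error in the fitted mean.

\begin{corollary}\label{cor:pred}
Under the assumptions of Theorem~\ref{thm:slope}, the minimizer of \eqref{eq:slope} obeys, for every $\epsilon>0$,
\[
\sup_{\|\beta\|_0\le k}\P\left(\|X\bh-X\beta\|^2>(1+\epsilon)\,\frac{4\sigma^2k\log(p/k)}{1+\sqrt{1-\delta}}\right)\longrightarrow0.
\]
\end{corollary}

\subsection{Convex programs}

By a \emph{symmetric convex program} we mean the minimization over $b$ of
\begin{equation}\label{eq:convex}
\mathcal L(y-Xb)+f(b),
\end{equation}
where $\mathcal L:\R^n\to\R$ is convex, and $f:\R^p\to\R$ is convex, invariant under permutations of the coordinates, and uniquely minimized at $0$. Both functions may depend on $k,n,p$ and $\sigma$. Examples are SLOPE with any weights, the Lasso and the elastic net, with squared, square-root, Huber or absolute loss.

\begin{theorem}\label{thm:convex}
Suppose $k/p\to0$, fix $0<\epsilon<1$, and let $t>0$ be any sequence such that
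\[
\frac{t^2}{n\sigma^2+t^2}\le(1-\epsilon)\,\delta .
\]
If the estimator $\bh$ solves a symmetric convex program, then
\[
\sup_{\|\beta\|_0\le k}\P\big(\|\bh-\beta\|\ge t\big)\longrightarrow1.
\]
This remains true if the program is chosen, using the data, from a fixed list of $\exp\{o(k\log(p/k))\}$ programs.
\end{theorem}

When $\limsup\delta<1$, this matches \eqref{eq:main}. So SLOPE is adaptively minimax within the class, which includes cross-validation over a grid. When $\liminf\delta>1$, the sequence $t$ is arbitrary, and every member of the class has unbounded worst-case error. The closest earlier result is that of Celentano and Montanari \cite{CM}, who established a barrier for convex penalized least squares under proportional asymptotics. Our regime and proof are different.

\subsection{The minimax risk}

It remains to compare SLOPE with arbitrary estimators. Let
\[
R=\inf_{\bh}\sup_{\|\beta\|_0\le k}\E\|\bh-\beta\|^2 .
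\]
Section~\ref{sec:alt} defines a subset selection estimator $\bsub$ that uses neither $k$ nor $\sigma$.

\begin{theorem}\label{thm:minimax}
Suppose $k/p\to0$ and $k\le n-3$. Then
\begin{equation}\label{eq:minimax}
\log\Big(1+\frac{R}{n\sigma^2}\Big)=(1+o(1))\,\frac{2k\log(p/k)}{n-k},
\end{equation}
and the same holds with $R$ replaced by the maximal risk of $\bsub$. In particular, $R=(1+o(1))\,n\sigma^2(e^\delta-1)$ if $\delta$ is bounded.

The formula also holds in probability. For $0<\epsilon<1$, put $r_\pm=n\sigma^2\big(\exp\{(1\pm\epsilon)\frac{2k\log(p/k)}{n-k}\}-1\big)$. Then
\[
\inf_{\bh}\sup_{\|\beta\|_0\le k}\P\big(\|\bh-\beta\|^2>r_-\big)\to1,
\qquad
\sup_{\|\beta\|_0\le k}\P\big(\|\bsub-\beta\|^2>r_+\big)\to0 .
\]
\end{theorem}

For $k\ge n-1$ the risk is infinite even when the support $S$ is known, since $X_S'X_S$ is then singular or has an inverse of infinite expected trace. Thus only $k=n-2$ is left out. The case $\delta\to0$ recovers the formula of \cite{GGWM}, now attained adaptively.

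The expression $e^\delta-1$ is the signal-to-noise ratio at the all-or-nothing transition for binary signals, conjectured by Gamarnik and Zadik \cite{GZ} and proved by Reeves, Xu and Zadik \cite{RXZ}. The impossibility result in \cite{RXZ} assumes $k\le p^{1/2-c}$ and a large signal-to-noise ratio. We need it without these restrictions, and we need an upper bound for arbitrary amplitudes.

Since $\delta/(1-\delta)>e^\delta-1$ for $0<\delta<1$, the three theorems combine as follows.

\begin{corollary}\label{cor:iff}
Suppose $k/p\to0$ and $k\le n-3$. The squared error of SLOPE is at most $(1+o(1))R$ with probability tending to one, uniformly over $k$-sparse vectors, if and only if $k\log(p/k)/n\to0$.
\end{corollary}

For example, at $\delta=1/2$ the worst-case error of SLOPE is asymptotically $n\sigma^2$, while the minimax risk is about $0.65\,n\sigma^2$.

\subsection{Organization and notation}

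Section~\ref{sec:alt} introduces $\bsub$ and states its risk bounds. Section~\ref{sec:slope} proves Theorem~\ref{thm:slope} and Corollary~\ref{cor:pred}. Section~\ref{sec:lower} contains the lower bounds. The Appendix supplies the remaining proofs.

From now on $\sigma=1$, which costs nothing by scaling. We write
\[
L=\log(p/k)\to\infty,\qquad K=\lceil kL\rceil .
\]
The set $S$ has exactly $k$ elements and contains the support of $\beta$, and $\bar S$ is its complement. The vector $h_S$ is $h$ with the coordinates outside $S$ set to zero, and $1_S$ is the indicator vector of $S$. The matrix $X_T$ consists of the columns in $T$, and $P_T$ projects onto their span. All $\oP$ and $\OP$ terms are uniform in $\beta$. By passing to subsequences we may always assume that $\delta\to\delta_0\in[0,\infty]$.

\section{An alternative to SLOPE}\label{sec:alt}

\subsection{Expected loss}

Su and Cand\`es suggested that their theorem should have a version in expectation. Over the whole sparsity class it does not.

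\begin{proposition}\label{prop:infinite}
If $p>n$, then SLOPE has $\sup_{\|\beta\|_0\le1}\E\|\bh-\beta\|^2=\infty$.
\end{proposition}

The cause is a rare event on which even noiseless recovery fails; see Appendix~\ref{app:alt}. So \eqref{eq:main} has to be a statement in probability, and attaining $R$ calls for another estimator.

\subsection{Subset selection}

For $1\le m\le p$, put
\[
\ell_m=\log(ep/m),\qquad \phi(m)=m\ell_m+10\,m\sqrt{\ell_m},
\]
with the convention that these products vanish at $m=0$. The function $\phi$ is increasing. Let $\RSS(T)=\|y-P_Ty\|^2$, and let $\widehat T$ minimize
\begin{equation}\label{eq:crit}
\crit(T)=\log\RSS(T)+\frac{2\phi(|T|)}{n-|T|}
\end{equation}
over all $T$ with $|T|\le n-3$. Then $\bsub$ is the least-squares fit on $\widehat T$. Complexity penalties of this general type go back to \cite{BM,BGH,Verzelen}. Ours is calibrated so that $e^{\crit(T)}$ bounds $n$ plus the squared error of the fit on $T$, up to a tight random factor, for all $T$ at once. This gives a bound valid at every sample size.

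\begin{proposition}\label{prop:coarse}
There is an absolute constant $C$ such that, for all $k\le n-3$ and all $k$-sparse $\beta$,
\[
\Big(\E\big(n+\|\bsub-\beta\|^2\big)^{5/4}\Big)^{4/5}\le Cn\exp\Big\{\frac{2\phi(k)}{n-k}\Big\}.
\]
\end{proposition}

For bounded $\delta$ the factor $C$ matters, and we remove it by showing that $\widehat T$ contains few false variables.

\begin{proposition}\label{prop:fine}
Suppose $\delta\le\Delta$ and $L\ge1$. There are $c,C>0$, depending only on $\Delta$, such that for all $k$-sparse $\beta$ and all $t\ge0$ with $(k+t)\sqrt L\le cn$,
\[
\P\Big(\|\bsub-\beta\|>\sqrt{n(e^\delta-1)}+C\sqrt{(k+t)\sqrt L}\Big)\le7e^{-t}.
\]
\end{proposition}

Both propositions are proved in Appendix~\ref{app:alt}.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:minimax}]
If $\delta_0=\infty$, use Proposition~\ref{prop:coarse}, the relation $\phi(k)\sim kL$, and Markov's inequality.

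Let $\delta_0<\infty$, so that $k/n\to0$. Put $Y=(\|\bsub-\beta\|-\sqrt{n(e^\delta-1)})_+$ and $t_1=cn/\sqrt L-k$. Since $k\sqrt L/n\to0$ and $L=O(n)$, we have $t_1\ge c'\sqrt n$ eventually. Integrating Proposition~\ref{prop:fine} over $0\le t\le t_1$ gives $\E\min(Y^2,C^2cn)=O(k\sqrt L)$. H\"older's inequality and Proposition~\ref{prop:coarse} give
\[
\E\big[Y^2\,1\{Y^2>C^2cn\}\big]=O(ne^{-t_1/5})=o(1).
\]
Thus $\E Y^2=o(kL)$. As $n(e^\delta-1)\ge2kL$, the bounds in expectation and in probability both follow.
\end{proof}

\section{SLOPE under Gaussian designs}\label{sec:slope}

The argument of \cite{SC} confines the support of the estimate to a small set on which $X$ is nearly an isometry. This is where the inflation and the factor $\log p$ enter. We make no attempt to locate the support, and compare objective values instead, using the Gaussian comparison method of \cite{Gordon,OTH,TOH}.

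\subsection{Preliminaries}

We use Gordon's inequality in the form given in \cite[Theorem 3]{TOH}.

\begin{lemma}\label{lm:gordon}
Let $G$, $g$ and $\xi$ be a matrix and two vectors with independent $\N(0,1)$ entries. Let $\mathcal A$ and $\mathcal B$ be compact sets and let $\Theta$ be continuous. For every $c\in\R$,
\[
\P\Big(\min_{a\in\mathcal A}\max_{b\in\mathcal B}\ b'Ga+\Theta(a,b)<c\Big)\le2\,\P\Big(\min_{a\in\mathcal A}\max_{b\in\mathcal B}\ \|a\|\,\xi'b+\|b\|\,g'a+\Theta(a,b)\le c\Big).
\]
\end{lemma}

Part (c) of the next lemma is due to Su and Cand\`es \cite[proof of Lemma 3.3]{SC}. Parts (a) and (b), and Lemma~\ref{lm:norm}, are checked in Appendix~\ref{app:slope}.

\begin{lemma}\label{lm:order}
Suppose $k/p\to0$ and let $\zeta\sim\N(0,I_{p-k})$.
\begin{enumerate}
\item[(a)] $\Lambda^2:=\sum_{i\le k}\lambda_i^2\sim2kL$, and $\sum_{i\le K}\lambda_i\sim K\sqrt{2L}$.
\item[(b)] The sum of the $K$ largest entries of $\zeta$ is $(1+\oP(1))K\sqrt{2L}$.
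\item[(c)] $\E\sum_{i\le p-k}(|\zeta|_{(i)}-\lambda_{k+i})_+^2=o(kL)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lm:norm}
Let $H(r)=\sqrt n\,(\sqrt{n+r^2}-\sqrt n)$. Let $z$ and $\xi$ be independent $\N(0,I_n)$ vectors, with $n\to\infty$, and let $\rho=O(\sqrt n)$. Then, uniformly in $0\le r\le\rho$,
\[
\|\sqrt n\,z+r\xi\|=\sqrt n\,\|z\|+H(r)+\OP(\rho).
\]
\end{lemma}

\subsection{Architecture of the proof}

Assume $\delta_0<1$. In terms of the error $h=b-\beta$, the objectives \eqref{eq:sqrt} and \eqref{eq:slope} are, up to an additive constant,
\[
Q_0(h)=\sqrt n\,\|z-Xh\|+J(\beta+h),\qquad Q_1(h)=Q_0(h)+\tfrac12\big(\|z-Xh\|-\sqrt n\big)^2 .
\]
We compare both with the deterministic function
\[
D(h)=H(\|h\|)+J(\beta+h_S).
\]
It has a unique minimizer $h^\circ$, which is supported on $S$. Since $J(\beta+h)\ge J(\beta+h_S)$, we have $h^\circ=\beta^\circ-\beta$.

The map $h\mapsto J(\beta+h_S)$ is $\Lambda$-Lipschitz by Cauchy--Schwarz. Optimality of $h^\circ$ along its own ray therefore gives $H'(\|h^\circ\|)\le\Lambda$. With $\tau=\sqrt{1+\|h^\circ\|^2/n}$, this says $\|h^\circ\|\le\tau\Lambda$, so that
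\begin{equation}\label{eq:ideal}
\tau^2\le\frac1{1-\Lambda^2/n},\qquad \|h^\circ\|^2\le\frac{\Lambda^2}{1-\Lambda^2/n}=(1+o(1))\frac{2kL}{1-\delta}.
\end{equation}
Set $\rho=\sqrt{kL}+\Lambda/\sqrt{1-\Lambda^2/n}$. Then $\rho^2\asymp kL$ and $\rho=O(\sqrt n)$. The proof has two halves: the objectives are nowhere much below $\sqrt n\|z\|+D$, and they nearly reach its minimum value close to $h^\circ$.

\begin{lemma}\label{lm:below}
We have $\min_{\|h\|\le\rho}\{Q_0(h)-D(h)\}\ge\sqrt n\,\|z\|-\oP(kL)$.
\end{lemma}

\begin{lemma}\label{lm:trial}
There is a random vector $\widetilde h$ such that $\|\widetilde h-h^\circ\|^2=\oP(kL)$ and
\[
Q_1(\widetilde h)\le\sqrt n\,\|z\|+D(h^\circ)+\oP(kL).
\]
\end{lemma}

\subsection{A uniform lower bound}

\begin{proof}[Proof of Lemma~\ref{lm:below}]
With $G=-\sqrt nX$, we have $\sqrt n\|z-Xh\|=\max_{\|u\|=1}\{u'Gh+\sqrt n\,u'z\}$. Apply Lemma~\ref{lm:gordon} conditionally on $z$. It then suffices to prove the same lower bound for the minimum over $\|h\|\le\rho$ of
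\[
\Big[\big\|\sqrt n\,z+\|h\|\xi\big\|-H(\|h\|)\Big]+\Big[g'h+J(\beta+h)-J(\beta+h_S)\Big].
\]
By Lemma~\ref{lm:norm}, the first bracket is $\sqrt n\|z\|+\OP(\rho)$, and $\rho=o(kL)$.

For the second bracket, assign the $k$ largest weights to the coordinates in $S$. The rearrangement inequality gives
\[
J(\beta+h)\ge J(\beta+h_S)+\sum_{i\le p-k}\lambda_{k+i}|h_{\bar S}|_{(i)},
\qquad
|g'h_{\bar S}|\le\sum_{i\le p-k}|g_{\bar S}|_{(i)}|h_{\bar S}|_{(i)} .
\]
So the second bracket is at least
\[
-\rho\,\|g_S\|-\rho\,\Big(\sum_{i\le p-k}\big(|g_{\bar S}|_{(i)}-\lambda_{k+i}\big)_+^2\Big)^{1/2}.
\]
This is $\oP(kL)$ by $\|g_S\|=\OP(\sqrt k)$ and Lemma~\ref{lm:order}(c).
\end{proof}

\subsection{A trial point}\label{sec:trial}

\begin{proof}[Proof of Lemma~\ref{lm:trial}]
Let $w=z-Xh^\circ$ and $d=\|w\|-\sqrt n$. As $h^\circ$ is deterministic, Lemma~\ref{lm:norm} gives $\sqrt n\|w\|=\sqrt n\|z\|+H(\|h^\circ\|)+\OP(\rho)$. Hence
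\[
Q_0(h^\circ)=\sqrt n\,\|z\|+D(h^\circ)+\oP(kL),\qquad d=H(\|h^\circ\|)/\sqrt n+\OP(1).
\]
It is therefore enough to arrange that $Q_1(\widetilde h)\le Q_0(h^\circ)+\oP(kL)$.

If $\delta_0=0$, take $\widetilde h=h^\circ$. Since $0\le H(r)\le r^2/2$, we get $Q_1(h^\circ)-Q_0(h^\circ)=d^2/2=\OP(1+\delta kL)=\oP(kL)$.

If $\delta_0>0$, then $n\asymp kL\asymp K$. Here we use false variables to shorten the residual to length $\sqrt n$. Put $u=w/\|w\|$ and $\zeta_j=\sqrt n\,X_j'u$ for $j\notin S$. Given $w$, the $\zeta_j$ are i.i.d.\ $\N(0,1)$ and independent of $(I-uu')X_{\bar S}$. Let $B$ index the $K$ largest of them, and set
\[
\widetilde h=h^\circ+a1_B,\qquad a=\frac{d_+\sqrt n}{K\sqrt{2L}} .
\]
Since $d_+=\OP(\sqrt n)$, we have $\|\widetilde h-h^\circ\|^2=a^2K=\OP(n/L)=\oP(n)$.

By Lemma~\ref{lm:order}(b), $a\,u'X1_B=(1+\oP(1))\,d_+$. The conditional mean of $\|a(I-uu')X1_B\|^2$ is at most $a^2K$. As $d_+=d+\OP(1)$, it follows that
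\begin{equation}\label{eq:resid}
\|z-X\widetilde h-\sqrt n\,u\|=\oP(\sqrt n).
\end{equation}
By the triangle inequality and Lemma~\ref{lm:order}(a),
\[
J(\beta+\widetilde h)\le J(\beta+h^\circ)+a\sum_{i\le K}\lambda_i=J(\beta+h^\circ)+\sqrt n\,d+\oP(n).
\]
Therefore $Q_1(\widetilde h)\le n+\sqrt n\,d+J(\beta+h^\circ)+\oP(n)=Q_0(h^\circ)+\oP(kL)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slope} and Corollary~\ref{cor:pred}}

On the ball $\|h\|\le\rho$, the Hessian of $h\mapsto H(\|h\|)$ is at least $(1+\rho^2/n)^{-3/2}I$. So $D(h)\ge D(h^\circ)+c\|h-h^\circ\|^2$ there, for a constant $c>0$.

Fix $0<\eta<1$ and $i\in\{0,1\}$. The sphere $\|h-h^\circ\|=\eta\sqrt{kL}$ lies in the ball. Since $Q_0\le Q_1$, Lemmas~\ref{lm:below} and~\ref{lm:trial} show that, uniformly on this sphere,
\[
Q_i(h)\ge\sqrt n\,\|z\|+D(h^\circ)+c\eta^2kL-\oP(kL)\ge Q_i(\widetilde h)+c\eta^2kL-\oP(kL).
\]
With probability tending to one, $\widetilde h$ lies inside the sphere and $Q_i>Q_i(\widetilde h)$ on the sphere. By convexity, every minimizer of $Q_i$ then lies inside. This proves $\|\bh-\beta^\circ\|^2=\oP(kL)$, and \eqref{eq:ideal} gives \eqref{eq:main}.

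For the corollary, let $\widehat h$ minimize $Q_1$. Its optimality condition and the two lemmas give
\[
\tfrac12\|X(\widehat h-\widetilde h)\|^2\le Q_1(\widetilde h)-Q_1(\widehat h)=\oP(kL).
\]
If $\delta_0=0$, then $\|X\widetilde h\|^2=(1+\oP(1))\|h^\circ\|^2$, and we conclude by \eqref{eq:ideal}. If $\delta_0>0$, then $z'u=\sqrt n/\tau+\oP(\sqrt n)$. Now \eqref{eq:resid} and \eqref{eq:ideal} yield
\[
\|X\widetilde h\|^2=2n(1-1/\tau)+\oP(n)\le2n\big(1-\sqrt{1-\delta}\big)+\oP(n).
\]
The leading term equals $4kL/(1+\sqrt{1-\delta})$. \qed

\section{Lower bounds}\label{sec:lower}

\subsection{Arbitrary estimators}

We prove the lower bound in probability in Theorem~\ref{thm:minimax}. The bound on $R$ follows from it by Markov's inequality. As in \cite{SC}, take $k$ disjoint blocks of $M=\lfloor p/k\rfloor$ coordinates and let $S$ contain one uniformly chosen index from each block. Let $\varphi_v$ denote the density of $\N(0,vI_n)$.

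\paragraph{Bounded $\delta$.}
Here $k/n\to0$. Define $s$ by $\log(1+s)=(1-\epsilon/2)\delta$, so that $ns\asymp kL$, and put $\beta=\sqrt{ns/k}\,1_S$. We show that a draw from the posterior hardly overlaps with $\beta$. The normalizing constant is handled by the planting trick, which is used for all-or-nothing results in \cite{MNSSZ}.

For a set $U$ of blocks, let $\beta_U$ be the part of $\beta$ in those blocks, and put $s_U=s|U|/k$ and $w_U=z+X\beta_U$. We have $\|X_S'z\|=\OP(\sqrt k)$, $\|X_S'X_S-I\|=\OP(\sqrt{k/n})$ and $\|z\|^2=n+\OP(\sqrt n)$. Expanding the square gives $\|w_U\|^2=(1+s_U)\|z\|^2+\oP(kL)$ uniformly in $U$. Therefore, uniformly in $U$,
\begin{equation}\label{eq:psi}
\log\big(M^{|U|}\varphi_{1+s_U}(w_U)\big)=\log\varphi_1(z)+\Psi(|U|/k)+\oP(kL),
\end{equation}
where $\Psi(x)=xk\log M-\frac n2\log(1+sx)$. This function is convex, with $\Psi(0)=0$ and $\Psi(1)=(\epsilon/2+o(1))\,kL$.

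The posterior gives a candidate $b$ the mass $\varphi_1(y-Xb)/Z$. Here $Z=M^k\pi(y\mid X)$, and $\pi(y\mid X)$ is the marginal density of $y$ given $X$. Since $\E[\varphi_{1+s}(y)/\pi(y\mid X)]=1$, Markov's inequality and \eqref{eq:psi}, with $U$ the set of all blocks, give
\[
\log Z\ge\log\varphi_1(z)+\Psi(1)-\oP(kL).
\]

Fix $0<\gamma<1$. Let $Z_\gamma$ be the sum of $\varphi_1(y-Xb)$ over the candidates that agree with $\beta$ in at least $\gamma k$ blocks. If $b$ differs from $\beta$ exactly in the blocks $U$, then $y-Xb=w_U-Xb_U$. Given $(\beta,X_S,z)$, the vector $Xb_U$ is $\N(0,s_UI_n)$. Hence
\[
\E[Z_\gamma\mid\beta,X_S,z]\le\sum_{|U|\le(1-\gamma)k}M^{|U|}\varphi_{1+s_U}(w_U).
\]
There are at most $2^k$ terms. Markov's inequality, \eqref{eq:psi} and convexity give
\[
\log Z_\gamma\le\log\varphi_1(z)+(1-\gamma)\Psi(1)+\oP(kL).
\]
Thus $Z_\gamma/Z\to0$ in probability for every $\gamma$. If $\beta^*$ is drawn from the posterior, it follows that
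\[
\E\big\|\E[\beta\mid X,y]\big\|^2=\E\langle\beta,\beta^*\rangle=o(ns).
\]

Now let $\bh$ be any estimator, and let $u$ be the unit vector along its positive part ($u=0$ if that part vanishes). Since $\beta\ge0$, we have $\|\bh-\beta\|^2\ge\|\beta\|^2-\langle u,\beta\rangle^2$. Moreover $\langle u,\beta\rangle\ge0$, and $\E\langle u,\beta\rangle\le\E\|\E[\beta\mid X,y]\|=o(\sqrt{ns})$. So $\|\bh-\beta\|^2\ge(1-\oP(1))\,ns$, uniformly over estimators. Finally $\limsup r_-/(ns)<1$, by convexity of the exponential.

\paragraph{Diverging $\delta$.}
Here $n=o(kL)$, and we use a change of measure, as in the converse bounds of \cite{ScC}. Put $\gamma=\epsilon/4$ and
\[
\log s=(1-3\gamma)\,\frac{2kL}{n-k}\to\infty,\qquad a^2=\frac{ns}{k}\ge s .
\]
Give the nonzero coefficients i.i.d.\ uniform values in $[a,2a]$. These unknown values are what replaces $n$ by $n-k$. Integrating over all of $\R^k$ bounds the density of $y$ given $(X,S)$:
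\[
\pi(y\mid X,S)\le a^{-k}\int_{\R^k}\varphi_1(y-X_S\theta)\,d\theta\le a^{-k}(2\pi)^{-(n-k)/2}\det(X_S'X_S)^{-1/2}.
\]
The determinant is a product of independent variables $\chi^2_d/n$, $n-k<d\le n$. Since $\E|\log(\chi^2_d/d)|$ is bounded and $\sum_{d\le n}\log(n/d)\le n$, its logarithm is $\OP(n)$. Also $\E\|y\|^2\le5ns$. Consequently
\[
\log\frac{\pi(y\mid X,S)}{\varphi_s(y)}\le\frac{n-k}2\log s+\OP(n)=(1-3\gamma)kL+\oP(kL).
\]

Given $\bh$, select in each block a coordinate where $|\bh|$ is largest. Let $E$ be the event that at least $(1-\gamma)k$ selections are correct. If $y$ had density $\varphi_s$ and were independent of $(X,S)$, then $E$ would have probability at most $2^kM^{-(1-\gamma)k}$. Therefore
\[
\P(E)\le\P\Big(\log\frac{\pi(y\mid X,S)}{\varphi_s(y)}>(1-2\gamma)kL\Big)+e^{(1-2\gamma)kL}\,2^kM^{-(1-\gamma)k}\longrightarrow0,
\]
uniformly over estimators. A block with a wrong selection contributes at least $\min_x\{(a-x)^2+x^2\}=a^2/2$ to the loss. Outside $E$ the loss is thus at least $\gamma ns/2$, which eventually exceeds $r_-$. This completes the proof of Theorem~\ref{thm:minimax}. \qed

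\subsection{Convex programs}

We now prove Theorem~\ref{thm:convex}. If $\delta_0=0$, it follows from the bound for arbitrary estimators, so assume $\delta_0>0$. The idea is to move a distance $t$ from $\beta$ toward the origin and show that the objective is still decreasing in that direction.

We first record that every direction is well correlated with some null column:
\begin{equation}\label{eq:cover}
\min_{\|u\|=1}\max_{j\notin S}X_j'u\ge(1-\oP(1))\sqrt{2L/n}.
\end{equation}
To see this, apply Lemma~\ref{lm:gordon} to $\min_u\max_B\sqrt n\sum_{j\in B}X_j'u$, where $B\subset\bar S$ ranges over sets of size $K$. The comparison problem has the value $\max_B\xi'1_B-\sqrt K\|g\|$, with $g\sim\N(0,I_n)$. By Lemma~\ref{lm:order}(b) and $n=O(K)$, this is $(1+\oP(1))K\sqrt{2L}$. Dividing by $K\sqrt n$ gives \eqref{eq:cover}.

\paragraph{Step 1: a constrained problem.}
Put $e=1_S/\sqrt k$, $\theta=100kt$ and $\beta=\theta e$. Let $\widetilde f$ equal $f$ on the ball $\|b\|\le\theta+t$ and $+\infty$ outside. It is still convex and permutation invariant. Let $b$ minimize
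\[
F(b)=\mathcal L(y-Xb)+\widetilde f(b)\qquad\text{subject to}\qquad e'b=\theta-t .
\]
This hyperplane meets the interior of the ball. So there are $\psi\in\partial\mathcal L(y-Xb)$ and $v\in\partial\widetilde f(b)$ such that
\begin{equation}\label{eq:kkt}
v-X'\psi=\mu e,\qquad\mu=e'v-\psi'Xe .
\end{equation}
Thus $\mu e\in\partial F(b)$. Any $\bar b$ with $\|\bar b-\beta\|<t$ lies in the ball and has $e'\bar b>e'b$. If $\mu>0$, then $F(\bar b)>F(b)$, so $\bar b$ does not minimize \eqref{eq:convex}. It remains to show that $\P(\mu>0)\to1$.

\paragraph{Step 2: the penalty.}
The component of $b$ orthogonal to $e$ has squared norm at most $(\theta+t)^2-(\theta-t)^2=4\theta t$. Hence, for $i\in S$ and $j\notin S$,
\[
b_i-b_j\ge(\theta-t)/\sqrt k-4\sqrt{\theta t}>0 .
\]
Exchanging $b_i$ and $b_j$ leaves $\widetilde f$ unchanged, so the subgradient inequality gives $v_i\ge v_j$. Also $v_j=X_j'\psi$ by \eqref{eq:kkt}. Together with \eqref{eq:cover}, this yields
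\begin{equation}\label{eq:pen}
e'v\ge\sqrt k\,\max_{j\notin S}X_j'\psi\ge(1-\oP(1))\sqrt\delta\,\|\psi\| .
\end{equation}

\paragraph{Step 3: the loss.}
Put $w=z+tXe$ and $X^\perp=X(I-ee')$. On the hyperplane, $y-Xb=w-X^\perp b$. Condition \eqref{eq:kkt} says only that $v-(X^\perp)'\psi$ is a multiple of $e$. We may therefore choose $(b,\psi,v)$ as a measurable function of $(w,X^\perp)$. Gaussian regression gives
\[
Xe=\frac{t}{n+t^2}\,w+\omega,\qquad\omega\sim\N\Big(0,\frac{I_n}{n+t^2}\Big)\ \text{independent of}\ (w,X^\perp).
\]
Moreover $\|w\|^2$ is distributed as $(1+t^2/n)\chi^2_n$. Since $n^{-1/2}=o(\sqrt\delta)$, we obtain
\begin{equation}\label{eq:loss}
\psi'Xe\le\Big(\frac{t}{\sqrt{n+t^2}}+\OP(n^{-1/2})\Big)\|\psi\|\le\big(\sqrt{1-\epsilon}+\oP(1)\big)\sqrt\delta\,\|\psi\| .
\end{equation}

By \eqref{eq:pen} and \eqref{eq:loss}, with probability tending to one, either $\psi=0$ or $\mu>0$. If $\psi=0$, then $\mu=e'v\ge0$ by \eqref{eq:pen}. Equality would give $v=0$, so that $b$ would minimize $\widetilde f$, which is impossible because $b\ne0$. Hence $\mu>0$ in this case too.

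For a list of $N$ programs, the same $\beta$ serves for all. The only random error term that depends on the program is $\omega'\psi/\|\psi\|$. Its maximum over the list is $\OP(\sqrt{\log(2N)/n})$, which is $\oP(\sqrt\delta)$ when $\log N=o(kL)$. \qed

\section{Discussion}

Under Gaussian designs with $k/p\to0$, the single number $\delta$ decides how good SLOPE is. SLOPE is minimax when $\delta\to0$. For $0<\delta<1$ it is optimal among symmetric convex programs, but exceeds the minimax risk by the factor $\delta/((1-\delta)(e^\delta-1))$. For $\delta>1$ all those programs fail, although the minimax risk stays finite up to $k=n-3$.

Three questions remain. First, all our proofs use the i.i.d.\ Gaussian design, and we do not treat the sub-Gaussian or correlated designs raised in \cite{SC}. Second, when $\delta\to\infty$, formula \eqref{eq:minimax} determines only the logarithm of the risk to first order. Third, $\bsub$ requires a search over subsets. We do not know whether a polynomial-time estimator can improve on $\delta/(1-\delta)$ in the worst case. The analysis of message passing under sublinear sparsity in \cite{Takeuchi} may be a starting point.

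\appendix
\section{Proofs of technical results}

\subsection{Proofs for Section~\ref{sec:alt}}\label{app:alt}

\begin{proof}[Proof of Proposition~\ref{prop:infinite}]
Almost surely there is a unique $b$ supported on $\{2,\dots,n+1\}$ with $Xb=X_1$. The event $J(b)\le\lambda_1/2$ has positive probability. Let $\beta=(a,0,\dots,0)$ with $a>0$. Comparing the objective at $\bh$ and at $ab$ gives $J(\bh)\le\|z\|^2/2+aJ(b)$. On the event, $J(\bh-\beta)\ge a\lambda_1/2-\|z\|^2/2$. Let $a\to\infty$ and apply Fatou's lemma.
\end{proof}

We need the exact law of a least-squares fit. Fix $T$ with $|T|=m\le n-3$, and let $\Err(T)$ be the squared error of the fit on $T$. Put $v_T=1+\|\beta_{\bar T}\|^2/n$. The vector $z+X\beta_{\bar T}$ is $\N(0,v_TI_n)$ and independent of $X_T$. Standard Wishart theory gives
\begin{equation}\label{eq:pivot}
n+\Err(T)=nv_T(1+F_T),\qquad\RSS(T)=v_TW_T,
\end{equation}
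where $W_T\sim\chi^2_{n-m}$ is independent of $F_T$, and $F_T$ is a ratio $\chi^2_m/\chi^2_{n-m+1}$ of independent variables. In particular $1/(1+F_T)\sim\mathrm{Beta}(\frac{n-m+1}2,\frac m2)$, with $F_T=0$ if $m=0$.

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
Put $d=n-m$ and $\Gamma_T=(n+\Err(T))/\RSS(T)=n(1+F_T)/W_T$. For $u>0$,
\[
\P(W_T\le nu)\le e^{n/2}\,\E e^{-W_T/(2u)}\le e^{n/2}u^{d/2}.
\]
The Beta function obeys $B(a,b)\ge\frac12\,4^{-a-b}$, as one sees by integrating over $[\frac14,\frac34]$. So for $m\ge1$,
\[
\E(1+F_T)^{d/2}=\frac{B(\frac12,\frac m2)}{B(\frac{d+1}2,\frac m2)}\le\pi\,2^{n+2}.
\]
As $n\ge4$, we conclude that $\P(\Gamma_T>x)\le e^{2n}x^{-d/2}$ for all $x>0$ and all $m\ge0$.

Let $\Xi=\max_T\,(n+\Err(T))\,e^{-\crit(T)}$. Since $\binom pm\le e^{m\ell_m}$, a union bound gives, for $x\ge e^4$,
\[
\P(\Xi>x)\le\sum_{m\le n-3}e^{2n-10m}x^{-(n-m)/2}=\sum_{m\le n-3}e^{-8m}(e^4/x)^{(n-m)/2}\le2(e^4/x)^{3/2}.
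\]
Hence $\E\,\Xi^{4/3}$ is bounded by an absolute constant. Finally, $\crit(\widehat T)\le\crit(S)$ and $\RSS(S)\le\|z\|^2$ give
\[
n+\Err(\widehat T)\le\Xi\,\|z\|^2\exp\{2\phi(k)/(n-k)\}.
\]
Apply H\"older's inequality with $\frac45=\frac34+\frac1{20}$.
\end{proof}

\begin{lemma}\label{lm:beta}
If $V\sim\mathrm{Beta}(d/2,j/2)$ for integers $d,j\ge1$, then for $x\ge0$,
\[
\P\Big(\frac d2\log\frac1V>j+\sqrt{2jx}+x\Big)\le e^{-x}.
\]
\end{lemma}

\begin{proof}
The variable $V$ is stochastically larger than a $\mathrm{Beta}(d/2,j)$ variable. The latter is a product of independent $\mathrm{Beta}(d/2+i,1)$ variables, $0\le i<j$, whose negative logarithms are exponential with rates at least $d/2$. So $\frac d2\log(1/V)$ is stochastically smaller than $\chi^2_{2j}/2$. Now use $\P(\chi^2_\nu\ge\nu+2\sqrt{\nu x}+2x)\le e^{-x}$ \cite[Lemma 1]{LM}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fine}]
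Put $\kappa=k+t$ and $\eta=\kappa\sqrt L/n\le c$. Below, $C$ depends only on $\Delta$ and may change from line to line. For a set $T$ with $m=|T|\le n-3$, write
\[
A=T\cap S,\qquad j=|T\setminus S|,\qquad G_T=\frac{n-m}2\log\frac{\RSS(A)}{\RSS(T)},\qquad x_j=j\ell_j+j+\kappa .
\]
The columns outside $S$ are independent of $(y,X_S)$. So $\RSS(T)/\RSS(A)\sim\mathrm{Beta}(\frac{n-m}2,\frac j2)$ for $j\ge1$, while $G_T=0$ for $j=0$. At most $e^{k+j\ell_j}$ sets $T$ have a given value of $j$. By Lemma~\ref{lm:beta}, with probability at least $1-4e^{-t}$, every $T$ satisfies
\begin{align}
G_T&\le j+\sqrt{2jx_j}+x_j\le\phi(j)-5j\sqrt{\ell_j}+2\kappa,\label{eq:G}\\
\tfrac{n-m+1}2\log(1+F_T)&\le2(m+x_j).\label{eq:F}
\end{align}
In \eqref{eq:G} we used $\sqrt{2jx_j}\le2j\sqrt{\ell_j}+j+\kappa$ and $\ell_j\ge1$. With probability at least $1-3e^{-t}$, we also have \cite[Corollary 5.35]{Vershynin}
\begin{equation}\label{eq:std}
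\|z\|\le\sqrt n+\sqrt{2t},\qquad\|P_Sz\|\le\sqrt k+\sqrt{2t},\qquad\sigma_{\min}(X_S)\ge1-\frac{\sqrt k+\sqrt{2t}}{\sqrt n}.
\end{equation}
We work on the intersection of these events, with $T=\widehat T$ and $a=|A|$.

\emph{Step 1: few false variables.} The inequality $\crit(T)\le\crit(A)$ implies $\phi(m)-\phi(a)\le G_T$. For $1\le i\le m$ we have $\sqrt{\ell_i}-\sqrt{\ell_m}\le\frac12(\ell_i-\ell_m)$. Since $m=a+j$, this gives
\[
\phi(a)+\phi(j)-\phi(m)\le6\Big(a\log\frac ma+j\log\frac mj\Big)\le6m\log2\le4.2\,(k+j).
\]
Combining with \eqref{eq:G}, we get $5j\sqrt{\ell_j}\le4.2(k+j)+2\kappa$, and so $j\sqrt{\ell_j}\le8\kappa$. In particular $m\le9\kappa\le n/2$ if $c$ is small.

If $j\ge k$, then $\ell_j\le\ell_k=L+1$. If $j<k$, then $j\ell_j\le j\ell_k+k$ and $\ell_k\le\ell_j$. In both cases $j\ell_j\le9\kappa\sqrt{L+1}$. Now \eqref{eq:F} gives $F_T\le C\eta$.

\emph{Step 2: the omitted coefficients.} By \eqref{eq:G}, $G_T\le\phi(m)+2\kappa$. The inequality $\crit(T)\le\crit(S)$ therefore yields
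\[
\log\frac{\RSS(A)}{\RSS(S)}\le\frac{2\phi(k)}{n-k}+\frac{2(G_T-\phi(m))}{n-m}\le\delta+C\eta .
\]
Since $\RSS(S)\le\|z\|^2$, it follows that
\[
\|(P_S-P_A)y\|^2=\RSS(A)-\RSS(S)\le\|z\|^2(e^{\delta+C\eta}-1).
\]
On the other hand, $(P_S-P_A)y=(I-P_A)X\beta_{S\setminus A}+(P_S-P_A)z$. The first term equals $Xh$ for a vector $h$ that is supported on $S$ and agrees with $\beta$ on $S\setminus A$. Hence
\[
\sigma_{\min}(X_S)\,\|\beta_{S\setminus A}\|\le\|z\|\sqrt{e^{\delta+C\eta}-1}+\|P_Sz\|.
\]
By \eqref{eq:std} and $\delta\le\Delta$, we obtain $\|\beta_{S\setminus A}\|\le\sqrt{n(e^\delta-1)}+C\sqrt{n\eta}$.

\emph{Step 3: conclusion.} We have $\beta_{\bar T}=\beta_{S\setminus A}$, so Step 2 shows that $v_T\le C$. By \eqref{eq:pivot},
\[
\sqrt{\Err(T)}\le\|\beta_{S\setminus A}\|+\sqrt{nv_TF_T}\le\sqrt{n(e^\delta-1)}+C\sqrt{n\eta}.\qedhere
\]
\end{proof}

\subsection{Proofs for Section~\ref{sec:slope}}\label{app:slope}

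\begin{proof}[Proof of Lemma~\ref{lm:order}(a) and (b)]
We have $K/p\to0$ and $\log(p/K)\sim L$. Uniformly in $i\le K$, $\lambda_i^2\sim2\log(p/i)$. Together with $\sum_{i\le m}\log(m/i)\le m$, this gives (a).

The sum in (b) is the maximum of at most $(ep/K)^K$ centered Gaussian variables of variance $K$. So its mean is at most $K\sqrt{2\log(ep/K)}$. Splitting $\zeta$ into $K$ groups shows that its mean is at least $K$ times the expected maximum of $\lfloor(p-k)/K\rfloor$ standard Gaussians, which is $(1+o(1))K\sqrt{2L}$. The sum is a $\sqrt K$-Lipschitz function of $\zeta$, so its variance is at most $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:norm}]
We have $z'\xi=\OP(\sqrt n)$ and $\|\xi\|^2=n+\OP(\sqrt n)$. Hence $\|\sqrt n\,z+r\xi\|^2=n(\|z\|^2+r^2)+\OP(n\rho)$, and so
\[
\|\sqrt n\,z+r\xi\|=\sqrt n\sqrt{\|z\|^2+r^2}+\OP(\rho).
\]
The derivative of $x\mapsto\sqrt{x^2+r^2}-x$ is at most $r/x$ in absolute value, and $\|z\|=\sqrt n+\OP(1)$. Therefore $\sqrt n\,(\sqrt{\|z\|^2+r^2}-\|z\|)=H(r)+\OP(\rho)$.
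\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABDJ} F. Abramovich, Y. Benjamini, D. Donoho and I. Johnstone. Adapting to unknown sparsity by controlling the false discovery rate. \emph{Ann. Statist.} 34, 2006.
\bibitem{BGH} Y. Baraud, C. Giraud and S. Huet. Gaussian model selection with an unknown variance. \emph{Ann. Statist.} 37, 2009.
\bibitem{Bellec} P. Bellec. The noise barrier and the large signal bias of the Lasso and other convex estimators. arXiv:1804.01230.
\bibitem{BK} P. Bellec and A. Kuchibhotla. First order expansion of convex regularized estimators. \emph{NeurIPS}, 2019.
\bibitem{BLT} P. Bellec, G. Lecu\'e and A. Tsybakov. Slope meets Lasso: improved oracle bounds and optimality. \emph{Ann. Statist.} 46, 2018.
\bibitem{BM} L. Birg\'e and P. Massart. Gaussian model selection. \emph{J. Eur. Math. Soc.} 3, 2001.
\bibitem{slope} M. Bogdan, E. van den Berg, C. Sabatti, W. Su and E. Cand\`es. SLOPE---adaptive variable selection via convex optimization. \emph{Ann. Appl. Stat.} 9, 2015.
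\bibitem{BKRS} Z. Bu, J. Klusowski, C. Rush and W. Su. Algorithmic analysis and statistical estimation of SLOPE via approximate message passing. arXiv:1907.07502.
\bibitem{CM} M. Celentano and A. Montanari. Fundamental barriers to high-dimensional regression with convex penalties. \emph{Ann. Statist.} 50, 2022.
\bibitem{Derumigny} A. Derumigny. Improved bounds for square-root Lasso and square-root Slope. \emph{Electron. J. Stat.} 12, 2018.
\bibitem{DMM} D. Donoho, A. Maleki and A. Montanari. The noise-sensitivity phase transition in compressed sensing. \emph{IEEE Trans. Inform. Theory} 57, 2011.
\bibitem{FZ} L. Feng and C.-H. Zhang. Sorted concave penalized regression. \emph{Ann. Statist.} 47, 2019.
\bibitem{GZ} D. Gamarnik and I. Zadik. High dimensional regression with binary coefficients. Estimating squared error and a phase transition. \emph{COLT}, 2017.
\bibitem{Gordon} Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Lecture Notes in Math.} 1317, 1988.
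\bibitem{GGWM} Y. Guo, S. Ghosh, H. Weng and A. Maleki. A note on the minimax risk of sparse linear regression. arXiv:2405.05344.
\bibitem{LM} B. Laurent and P. Massart. Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.} 28, 2000.
\bibitem{MNSSZ} E. Mossel, J. Niles-Weed, Y. Sohn, N. Sun and I. Zadik. Sharp thresholds in inference of planted subgraphs. \emph{COLT}, 2023.
\bibitem{Ndaoud} M. Ndaoud. Scaled minimax optimality in high-dimensional linear regression: a non-convex algorithmic regularization approach. arXiv:2008.12236.
\bibitem{OTH} S. Oymak, C. Thrampoulidis and B. Hassibi. The squared-error of generalized LASSO: a precise analysis. arXiv:1311.0830.
\bibitem{RXZ} G. Reeves, J. Xu and I. Zadik. The all-or-nothing phenomenon in sparse linear regression. arXiv:1903.05046.
\bibitem{ScC} J. Scarlett and V. Cevher. Limits on support recovery with probabilistic models: an information-theoretic framework. \emph{IEEE Trans. Inform. Theory} 63, 2017.
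\bibitem{SvdG} B. Stucky and S. van de Geer. Sharp oracle inequalities for square root regularization. \emph{J. Mach. Learn. Res.} 18, 2017.
\bibitem{SC} W. Su and E. Cand\`es. SLOPE is adaptive to unknown sparsity and asymptotically minimax. \emph{Ann. Statist.} 44:1038--1068, 2016. arXiv:1503.08393.
\bibitem{Takeuchi} K. Takeuchi. Generalized approximate message-passing for compressed sensing with sublinear sparsity. arXiv:2409.06320.
\bibitem{TOH} C. Thrampoulidis, S. Oymak and B. Hassibi. Regularized linear regression: a precise analysis of the estimation error. \emph{COLT}, 2015.
\bibitem{Vershynin} R. Vershynin. Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing}, Cambridge University Press, 2012.
\bibitem{Verzelen} N. Verzelen. Minimax risks for sparse regressions: ultra-high dimensional phenomenons. \emph{Electron. J. Stat.} 6, 2012.
\bibitem{WWM} S. Wang, H. Weng and A. Maleki. Does SLOPE outperform bridge regression? arXiv:1909.09345.
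\end{thebibliography}

\end{document}
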